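\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem*{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\newtheorem*{definition}{Definition}

\newcommand{\CM}{\mathbb{C}}
\newcommand{\RM}{\mathbb{R}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Separatrices and petals]{Separatrices and petals\\ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Camacho and Sad proved that a singular point of a planar holomorphic vector field lies on an
invariant curve. Abate proved that an isolated fixed point of a planar map tangent to the identity
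carries a parabolic curve. In dimension three the first statement is false, and the second was known
under additional hypotheses only. We prove that, in any dimension, an isolated singular point of a
vector field is the limit of a solution defined on a half-plane of complex time. Our main theorem
states that every isolated multiple fixed point of a local biholomorphism has an attracting and a
repelling petal. This extends the existence part of the Leau--Fatou flower theorem to all dimensions,
with no non-degeneracy condition and no arithmetic condition on the eigenvalues.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

One of the oldest questions about a singular point of a holomorphic differential equation is whether
some solution goes to it. For planar vector fields, Camacho and Sad gave the best possible answer:
there is always a {\em separatrix}, an invariant analytic curve through the point~\cite{CS}. Ten years
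later G\'omez-Mont and Luengo found isolated singularities in dimension three without any
separatrix~\cite{GL}, and such examples exist in all higher dimensions~\cite{LO}. Separatrices can be
recovered when the field has symmetries~\cite{RR}, and on singular surfaces Camacho and Rosas found a
substitute for them~\cite{CR}.

Normal forms provide another road to invariant varieties. It leads from Pyartli's invariant
cylinders~\cite{Pyartli} and Stolovitch's resonant cone~\cite{Stolovitch} to the versal deformations of
Garay and van Straten~\cite{GvS}, and to the work of Mart\'in-Vega and Panazzolo on the Bruno
ideal~\cite{MP}. These results draw on the linear part of the field and, beyond the plane, on small
divisor conditions. It is therefore natural to ask what remains when nothing is assumed, except that
the singular point is isolated.

The two simplest equations suggest an answer. The solution $e^{-t}$ of $\dot x=-x$ and the solution
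$-1/t$ of $\dot x=x^2$ both tend to the origin on a {\em half-plane} of complex time. In the first
case the half-plane is imposed by the eigenvalue. In the second case the singular point is multiple,
any half-plane will do, and the convergence is slow. We shall see that this is the general picture.

The same question arises for maps, and in particular for the holonomy of a resonant separatrix. In one
variable, Leau and Fatou showed that an isolated multiple fixed point is surrounded by {\em petals},
on which the map is the translation $t\mapsto t+1$ of a half-plane~\cite{Leau,Fatou}. In several
variables the counterpart of a petal is called a {\em parabolic curve}. For maps tangent to the
identity, \'Ecalle and Hakim constructed such curves along non-degenerate characteristic
directions~\cite{Ecalle,Hakim}. Abate proved that in dimension two they exist as soon as the fixed
point is isolated~\cite{Abate}, a result which can also be derived from the Camacho--Sad
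theorem~\cite{BCL}. Planar maps with eigenvalues $1$ and $e^{2\pi i\alpha}$ were studied by Bracci and
Molino~\cite{BM}. In arbitrary dimension, L\'opez-Hernanz, Rib\'on, Sanz and Vivas constructed stable
manifolds along a given formal invariant curve~\cite{LRSV}.

From dimension three on, there may be no such formal curve to follow. Abate and Tovena exhibited maps
tangent to the identity with no parabolic curve surviving all blow-ups~\cite{AT}; see also~\cite{MR}
and the survey~\cite{Abate_survey}. To our knowledge it was not known whether a map tangent to the
identity, with an isolated fixed point, must have even one non-trivial orbit converging to that point.

We prove that petals always exist. More precisely, {\em an isolated fixed point of a local
biholomorphism of $\CM^n$ has a slowly converging petal if and only if it is multiple}
(see~\ref{SS::petal}). The eigenvalues other than $1$ are arbitrary and Jordan blocks are allowed. For
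vector fields, we show that every isolated singular point is the limit of a solution defined on a
half-plane (see~\ref{SS::separatrix}). If the point is multiple, it is the limit of a trajectory in
every direction of time (see~\ref{SS::fields}).

The proofs use neither blow-ups nor normal forms. For a vector field, one follows a solution on the
largest disc of time on which it stays in a ball, and moves the origin of time to the exit point. This
short argument is in the spirit of the lemmas of Zalcman and Brody~\cite{Zalcman,Brody}, and of
P\'erez-Marco's construction of invariant continua~\cite{PM}. For a map there are two real
difficulties: complex time does not exist, and the half-plane must not be horizontal. We replace the
flow by a high order jet of a divergent formal flow, with exponentially small errors as in Neishtadt's
averaging theorem~\cite{Neishtadt}. The escape from the ball is then measured by a subharmonic function
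of time. This function has logarithmic growth, so it is almost radial at suitable scales, and this
allows us to choose the direction of the half-plane.

We make no claim on the number of petals or on the existence of a tangent direction.

\section{Separatrices and petals}

\subsection{Half-planes}
For $\theta\in\RM$ we put
\[ d_\theta(t):=\Re(e^{-i\theta}t),\qquad H_\theta:=\{t\in\CM:\ d_\theta(t)>0\}. \]
A holomorphic map $\g:H_\theta\to\CM^n$ {\em tends to the origin} if $\g(t)\to0$ as
$d_\theta(t)\to+\infty$. After a translation of $t$, such a map takes its values in any given
neighbourhood of the origin. We call it {\em slow} if, in addition, there is no $c>0$ with
$\g=O(e^{-cd_\theta})$.

Let $G:(\CM^n,0)\to(\CM^n,0)$ be a germ with an isolated zero. Its {\em multiplicity} $\mu$ is the
codimension of the ideal generated by its components. We have $\mu\geq2$ precisely when $DG(0)$ is not
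invertible. The ideal contains all monomials of degree $\mu$, so that near the origin
\begin{equation}\label{E::loj}
|x|^\mu\leq C\,|G(x)|.
\end{equation}
This applies to a vector field $G=X$ with an isolated singular point, and to $G=F-\Id$ for a map $F$
with an isolated fixed point. Such a fixed point is {\em multiple}, that is $\mu\geq2$, precisely when
$1$ is an eigenvalue of $DF(0)$.

\subsection{The separatrix theorem}\label{SS::separatrix}
\begin{definition}
A {\em half-plane separatrix} of a vector field $X$ is a non-constant solution $\g:H_\theta\to\CM^n$
of $\g'=X(\g)$ which tends to the origin.
\end{definition}

\begin{theorem}
Every germ of holomorphic vector field on $(\CM^n,0)$ with an isolated singular point has a half-plane
separatrix. It satisfies $\g=O(d_\theta^{-1/\mu})$.
\end{theorem}

\begin{proof}
Let $B$ be an open ball such that $X$ is defined and \eqref{E::loj} holds near $\overline B$. Choose
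$\tau>0$ such that the flow $\varphi_t$ is defined on $\overline B$ for $|t|\leq\tau$.

For $x\in B\setminus\{0\}$, let $\rho(x)$ be the largest radius for which the solution $\g_x$ starting
at $x$ is defined on $|t|<\rho(x)$ with values in $B$. It is finite by Liouville's theorem, and
$\rho(x)\to\infty$ as $x\to0$. With $k=\rho/(\rho+\tau)$, the formula
$\g_x(t)=\varphi_{(1-k)t}(\g_x(kt))$ extends $\g_x$ to $|t|<\rho+\tau$. By maximality, there is a time
$t_x$ with $|t_x|=\rho(x)$ and $\g_x(t_x)\in\partial B$.

Let $x$ tend to $0$ along a sequence for which $\g_x(t_x)$ converges to a point $y\in\partial B$ and
$-t_x/|t_x|$ converges to some $e^{i\theta}$. The maps $t\mapsto\g_x(t_x+t)$ take values in $B$ on discs
which converge to $H_\theta$. A subsequence converges to a solution $\g:H_\theta\to\overline B$. It
equals $\varphi_t(y)$ for small $t$, so it is not constant. Cauchy's inequality gives
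$|X(\g)|=|\g'|\leq C/d_\theta$, and we conclude by \eqref{E::loj}.
\end{proof}

This argument gives no control of $\theta$. The rest of the paper is devoted to obtaining that control,
and to dispensing with the flow.

\subsection{The petal theorem}\label{SS::petal}
Let $F$ be a germ of biholomorphism of $(\CM^n,0)$. For $|\theta|<\pi/2$, the half-plane $H_\theta$ is
mapped into itself by $t\mapsto t+1$.

\begin{definition}
A {\em petal} of $F$ is a non-constant holomorphic map $\g:H_\theta\to\CM^n$, with $|\theta|<\pi/2$,
which tends to the origin and satisfies
\begin{equation}\label{E::petal}
\g(t+1)=F(\g(t)).
\end{equation}
\end{definition}

\begin{theorem}
Let the origin be an isolated fixed point of $F$, of multiplicity $\mu$.
\begin{enumerate}[{\rm 1)}]
\item If $\mu\geq2$, then $F$ has a slow petal on $H_\theta$ for a dense set of
$\theta\in\,]-\pi/2,\pi/2[$.
\item If moreover no eigenvalue of $DF(0)$ has modulus less than $1$, for instance if $F$ is tangent
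to the identity, then this holds for every $\theta\in\,]-\pi/2,\pi/2[$.
\item If $\mu=1$, then $F$ has no slow petal.
\end{enumerate}
Every slow petal is an injective immersion into $\CM^n\setminus\{0\}$ and satisfies
$\g=O(d_\theta^{-1/\mu})$.
\end{theorem}

The theorem applied to $F^{-1}$ gives repelling petals. If we restrict a slow petal to a sector around
the positive real axis and use $1/t$ as a parameter, we get a parabolic curve in the sense
of~\cite{Abate}. A slow petal is not contained in the stable manifold of $F$, on which convergence is
uniformly exponential.

\subsection{First properties of petals}\label{SS::first}
The following lemma contains part 3) and the last sentence of the theorem.

\begin{lemma}
Let $\g\not\equiv0$ be a holomorphic solution of \eqref{E::petal} on $H_\theta$, with values in a ball
on which \eqref{E::loj} holds for $G=F-\Id$. Then $\g$ is a petal and $\g=O(d_\theta^{-1/\mu})$. If $\g$
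is slow, then $\mu\geq2$ and $\g$ is an injective immersion avoiding the origin.
\end{lemma}

\begin{proof}
Let $M(\ell)$ be the supremum of $|\g|$ on $\{d_\theta>\ell\}$. For $d_\theta(t)>\ell+h$, Cauchy's
inequality gives
\[ |\g(t)|^\mu\leq C|\g(t+1)-\g(t)|\leq C M(\ell)/h .\]
This proves the first assertion. If $\mu=1$, it gives $M(\ell+2C)\leq M(\ell)/2$, so $\g$ is not slow.

A bounded holomorphic function on $H_\theta$ which vanishes at the positive integers is zero, because
these points violate the Blaschke condition. By \eqref{E::petal}, the zeros of $\g$ and of $\g'$ are
stable under $t\mapsto t+1$. Applying the remark to $\g(t_0+t)$ and $\g'(t_0+t)$, we see that there are
no such zeros.

In the same way, $\g(t_1)=\g(t_2)$ implies $\g(t_1+t)\equiv\g(t_2+t)$. Suppose that the period
$a=t_2-t_1$ is not zero. If $d_\theta(a)\neq0$, then $\g\equiv0$ since $\g$ tends to the origin. If
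$d_\theta(a)=0$, then $\g$ is a holomorphic function of $\exp(-2\pi e^{-i\theta}t/|a|)$ on the unit disc
which vanishes at $0$. In that case it is not slow.
\end{proof}

\subsection{Examples and counter-examples}
The equation $\dot x=-x$ shows that the half-plane in the separatrix theorem cannot be replaced by a
wider sector, and that its direction cannot be prescribed at a simple singular point. The examples
of~\cite{GL} show that a half-plane separatrix need not lie on an analytic curve through the origin.

The map $(x,y)\mapsto(x,y+x^2)$ is tangent to the identity, and its only bounded orbits are its fixed
points. So the fixed point must be assumed isolated. The maps of~\cite{AT} with an isolated fixed point
do have petals by our theorem, although they have no parabolic curve of the robust kind considered
there.

\section{The formal flow}
In this section and the next, the origin is an isolated multiple fixed point of $F$. We write
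$Tf(t)=f(t+1)$ and $\partial=d/dt$.

\subsection{Adapted norms}\label{SS::norms}
Write $\CM^n=E_1\oplus E_2$, where $E_1\neq0$ is the generalised eigenspace of $L=DF(0)$ for the
eigenvalue $1$, and $E_2$ is the sum of the other generalised eigenspaces. Let $\pi_1,\pi_2$ be the
projections and put
\[ \Lambda:=L|_{E_2},\qquad L_0:=\Id\oplus\Lambda,\qquad R:=F-L_0 .\]
We fix a norm on $E_2$ once and for all.

Let $0<\e<1$. Since $L-\Id$ is nilpotent on $E_1$, there is a norm on $E_1$ for which it has norm at
most $\e/2$. We give $\CM^n$ the maximum of the two norms. We then choose $\delta>0$ such that, on the
ball $|x|\leq10\delta$, the map $R$ is $\e$-Lipschitz and \eqref{E::loj} holds. On this ball $F$ is
$A$-Lipschitz, with $A:=\max(1,\|\Lambda\|)+1$.

The number $\e$ will be chosen last. It is essential that the constants
$A,c_0,C_1,\nu,k_0,\kappa,Q,Q',c,C_2$ introduced below depend neither on $\e$, nor on $\delta$, nor on
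the norm of $E_1$.

\subsection{A formal solution}\label{SS::formal}
Fix a vector $\xi\neq0$ with $L\xi=\xi$.

\begin{proposition}
There is a formal series
\[ \Phi(t)=\sum_{k\geq1}P_k(t)s^k \]
with $\Phi(t+1)=F(\Phi(t))$, whose coefficients are $\CM^n$-valued polynomials such that
\[ P_1=\xi,\qquad \deg P_k\leq n(k-1),\qquad \pi_1P_k(0)=0\quad(k\geq2).\]
Some coefficient $P_{k_0}$ is not constant.
\end{proposition}

\begin{proof}
For $k\geq2$ the equation reads $(T-L)P_k=q_k$. Here $q_k$ is a sum of products of at least two
components of earlier $P_j$'s, whose indices add up to $k$. By induction, $\deg q_k\leq n(k-2)$.

On $E_2$-valued polynomials of bounded degree, $T-\Lambda=(\Id-\Lambda)+(T-1)$ is invertible because
$T-1$ is nilpotent. On $E_1$, let $\Sigma q$ denote the polynomial vanishing at $0$ with
$(T-1)\Sigma q=q$. Then
\[ \pi_1P_k=\sum_{j=0}^{n-1}\Sigma^{j+1}(L-\Id)^j\pi_1q_k \]
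is a solution which vanishes at $0$, and its degree is at most $\deg q_k+n$.

If all the $P_k$ were constant, $\Phi$ would be a non-zero formal curve annihilating $F-\Id$. This is
impossible, as the ideal of $F-\Id$ contains all monomials of degree $\mu$.
\end{proof}

The series $\Phi$ is in general divergent, and we shall only use its jets.

\subsection{The escape function}\label{SS::escape}
For $K\geq2$, let $J_K$ be the space of $\CM^n$-valued power series in $s$ without constant term, modulo
$s^K$. We use the Carath\'eodory--Fej\'er norms
\[ \|p\|_r:=\min\Big\{\sup_{|s|<r}|h(s)|:\ h \text{ holomorphic},\ h\equiv p \bmod s^K\Big\}. \]
The minimum exists by Montel's theorem. By the Schwarz lemma, $\|p\|_r$ is strictly increasing in $r$
for $p\neq0$. By Cauchy's inequality, the coefficients of $p$ satisfy
\begin{equation}\label{E::cauchy}
|p_k|\,r^k\leq\|p\|_r\qquad(k<K).
\end{equation}

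The merit of these norms is that composition costs nothing:
\begin{equation}\label{E::lip}
\|R(p)-R(q)\|_r\leq\e\|p-q\|_r\quad\text{ if }\ \|p\|_r,\|q\|_r\leq\delta.
\end{equation}
Indeed, if $h$ and $g$ are minimal representatives of $q$ and $p-q$, then $R(h+g)-R(h)$ represents
$R(p)-R(q)$.

\begin{definition}
The {\em escape function} $V_K:\CM\to\RM$ is defined by the condition that the class of $\Phi(t)$ in
$J_K$ satisfies
\[ \|\Phi(t)\|_r=\delta\quad\text{ for }\ r=e^{-V_K(t)}. \]
We put $v_K(N):=\max_{|t|\leq N}V_K(t)$.
\end{definition}

\begin{lemma}
The function $V_K$ is continuous and subharmonic. The function $v_K(N)$ is convex in $\log N$, with
slopes at most $n$. For $K>k_0$ and large $N$,
\begin{equation}\label{E::lower}
v_K(N)\geq\frac{\log N}{k_0}-C,
\end{equation}
where $C$ is independent of $K$ and $N$.
\end{lemma}

\begin{proof}
The norm $\|\Phi(t)\|_r$ is continuous in $(t,r)$ and increases strictly from $0$ to $\infty$ with $r$.
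So $V_K$ is well defined and continuous.

Suppose that $V_K\leq\Re g$ on the boundary of a disc, where $g$ is a polynomial. The substitution
$s\mapsto e^{-g(t)}s$ in $\Phi(t)$ gives a holomorphic map from the disc to $J_K$, whose norm
$\|\cdot\|_1$ is at most $\delta$ on the boundary. The same bound holds inside, so $V_K\leq\Re g$ on the
disc. Thus $V_K$ is subharmonic, and $v_K$ is convex in $\log N$.

The bound on the degrees gives $V_K(t)\leq n\log|t|+O(1)$ at infinity, which bounds the slopes.
Finally, \eqref{E::cauchy} gives $k_0V_K(t)\geq\log(|P_{k_0}(t)|/\delta)$, which implies
\eqref{E::lower}.
\end{proof}

\subsection{Polynomials of low degree}\label{SS::low}
On polynomials whose degree is small compared with the radius of the disc, the difference operator
behaves like a derivative. Given $c_0>0$, $N>0$ and $0\leq a\leq c_0$, we introduce the weight
\[ w(t):=\exp\big(a\min(|t|,N)+c_0\max(|t|-N,0)\big). \]
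For a polynomial $f$ with values in $J_K$, we put $|f|_w:=\sup_{t\in\CM}\|f(t)\|_r/w(t)$.

\begin{lemma}
There are constants $0<c_0\leq1$ and $C_1$, depending only on $\Lambda$, with the following properties.
Let $\deg f\leq c_0N$ and $q=(T-L_0)f$. Then
\begin{enumerate}[{\rm 1)}]
\item the suprema defining $|f|_w$ and $|q|_w$ are attained in the disc $|t|\leq N$;
\item $|\partial f|_w\leq C_1|q|_w$;
\item if $a>0$ and $\pi_1f(0)=0$, then $|f|_w\leq(C_1/a)\,|q|_w$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the maximum principle at infinity, for $|t|\geq N$ the norm of $f(t)$ exceeds its maximum on the
circle of radius $N$ at most by the factor $(|t|/N)^{c_0N}\leq e^{c_0(|t|-N)}$. The same holds for $q$,
whence 1).

The function $\log w$ is $c_0$-Lipschitz. Cauchy's inequality on circles of radius $1/c_0$ shows that
the operator $\partial$ has norm at most $ec_0$. We choose $c_0$ so small that
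\[ \|T-1\|\cdot\|(\Id-\Lambda)^{-1}\|\leq\frac12,\qquad
\Big\|\frac{\partial}{e^\partial-1}\Big\|\leq2, \]
where $T=e^\partial$ and the last operator is defined by its power series. It follows that
\[ |\pi_2f|_w\leq2\|(\Id-\Lambda)^{-1}\|\,|q|_w,\qquad |\partial\pi_1f|_w\leq2|q|_w. \]
This gives 2). For 3), we integrate the second inequality along rays from $0$ and use
$\int_0^u w\leq w(u)/a$.
\end{proof}

\subsection{Raising the order of the jet}\label{SS::raise}
The divergence of $\Phi$ is harmless as long as the order of the jet is small compared with the time.

\begin{lemma}
Let $0<a\leq c_0$ and $\e\leq a/(2C_1)$. Let $K$ be large enough and $N=K/a$. Then
\[ v_{K'}(N)\leq v_K(N)+\log8\qquad\text{ whenever }\ K\leq K'\leq c_0N/n. \]
\end{lemma}

\begin{proof}
Put $r=e^{-v_K(N)}$ and $r'=e^{-v_{K'}(N)}$, and suppose that $r'\leq r/8$. Let
\[ p(t):=\sum_{k<K}P_k(t)s^k. \]
For $|t|\leq N$, \eqref{E::cauchy} gives $|p(t)|\leq\delta$ on $|s|\leq r/2$ and $|p(t)|\leq\delta/7$ on
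$|s|\leq r/8$. Now $p(t+1)$ is the part of degree less than $K$ of $F(p(t))$, and the latter is bounded
by $A\delta$ on $|s|\leq r/2$. The remainder $E(t):=F(p(t))-p(t+1)$ therefore satisfies
\[ |E(t)|\leq2A\delta\,4^{-K}\qquad(|t|\leq N,\ |s|\leq r/8). \]

We now work in $J_{K'}$ with the norm $\|\cdot\|_{r'}$. The polynomial $f=\Phi-p$ has degree at most
$nK'\leq c_0N$. It satisfies $\pi_1f(0)=0$ and
\[ (T-L_0)f=R(\Phi)-R(p)+E. \]
On $|t|\leq N$, both $\Phi$ and $p$ have norm at most $\delta$. So \eqref{E::lip} and the lemma
of~\ref{SS::low} yield
\[ |f|_w\leq\frac{C_1}{a}\big(\e|f|_w+2A\delta\,4^{-K}\big),\qquad\text{hence}\qquad
|f|_w\leq\frac{4AC_1}{a}\,\delta\,4^{-K}. \]
On the disc $|t|\leq N$ we have $w\leq e^{aN}=e^K$. Thus $\|f(t)\|_{r'}\leq\delta/2$ there if $K$ is
large, and $\|\Phi(t)\|_{r'}<\delta$ on the whole closed disc. This contradicts the definition of $r'$.
\end{proof}

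\subsection{The slope of the escape function}\label{SS::slope}
We fix an integer $\nu\geq n/c_0$ and an even integer $Q$ with $\log Q\geq8k_0$, and we put
$\kappa:=1/(2k_0)$.

\begin{proposition}
Assume that $\e\leq1/(2C_1\nu Q)$. For infinitely many even $K$, the slope of $v_K$ with respect to
$\log N$ is at least $\kappa$ for all $N\geq\nu QK$.
\end{proposition}

\begin{proof}
Put $K_j=Q^j$, $N_j=\nu K_j$ and $u_j=v_{K_j}(N_j)$. By \eqref{E::lower}, there are infinitely many $j$
with
\[ u_{j+1}-u_j\geq\frac{\log Q}{k_0}-1. \]
The previous lemma, with $a=1/(\nu Q)$, gives $u_{j+1}\leq v_{K_j}(N_{j+1})+\log8$ for large $j$. Hence,
for infinitely many $j$,
\[ v_{K_j}(QN_j)-v_{K_j}(N_j)\geq\frac{\log Q}{k_0}-4\geq\kappa\log Q. \]
We conclude by convexity.
\end{proof}

\section{From jets to petals}

\subsection{Choosing the direction}\label{SS::direction}
We use the following compactness theorem~\cite[Theorem 4.1.9]{Hormander}. Let $V_j$ be subharmonic
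functions on $\CM$ which are locally uniformly bounded above and do not tend locally uniformly to
$-\infty$. Then a subsequence converges in $L^1_{loc}$ to a subharmonic function $U$, and along it
$\limsup\sup_ZV_j\leq\sup_ZU$ for every compact set $Z$.

\begin{lemma}
Given $\kappa,\eta>0$ and $n$, there is a constant $Q'$ with the following property. Let $V$ be
continuous and subharmonic on $\CM$. Assume that $\max_{|t|\leq N}V$ has slopes in $[\kappa,n]$ with
respect to $\log N$, for $N\geq N_0$. Then for every $\theta_0$ there are a closed disc $D$, of radius
$N\in[N_0,Q'N_0]$, and a point $t_*\in\partial D$ such that
\begin{enumerate}[{\rm 1)}]
\item the inward normal of $D$ at $t_*$ is $e^{i\theta}$, with $|\theta-\theta_0|\leq\eta$;
\item for all $t\in D$,
\[ V(t)\leq V(t_*)-\frac{\kappa}{2N}\dist(t,\partial D). \]
\end{enumerate}
\end{lemma}

\begin{proof}
By a rotation we may assume that $\theta_0=0$. Suppose that there are counter-examples $V_j$ with
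$Q'_j\to\infty$. The slopes are monotone and bounded. So the admissible range of $\log N$ contains an
interval, of length tending to infinity, on which they vary by $o(1)$. We rescale $t$ so that the middle
of this interval corresponds to $N=1$, and we add a constant so that $\max_{|t|\leq1}V_j=0$. Along a
subsequence, there is a $\kappa'\geq\kappa$ with
\[ \max_{|t|\leq\rho}V_j\longrightarrow\kappa'\log\rho\qquad\text{for all }\rho>0, \]
and $V_j\to U$ in $L^1_{loc}$. We have $U\leq\kappa'\log|t|$, with equality at some point of the unit
circle. The maximum principle on $\CM^*$ shows that $U=\kappa'\log|t|$.

Take $D=\{|t+1/10|\leq1\}$, and let $t_j\in\partial D$ be a point where $V_j|_D$ is maximal. The function
$U|_D$ has a strict maximum at $-11/10$, where the inward normal is $1$. By the convergence in
$L^1_{loc}$ and the bound on compact sets, $t_j\to-11/10$ and $V_j(t_j)\to\kappa'\log(11/10)$.

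The concentric disc of radius $1/2$ lies in $|t|\leq6/10$, and $\log(11/6)>1/2$. So
$V_j\leq V_j(t_j)-\kappa/2$ on this disc for large $j$, which gives 2) there. On the remaining annulus,
comparison with a harmonic function gives
\[ V_j(t)\leq V_j(t_j)+\frac{\kappa}{2}\,\frac{\log|t+1/10|}{\log2}
\leq V_j(t_j)-\frac\kappa2\dist(t,\partial D). \]
Thus $V_j$ is not a counter-example for large $j$.
\end{proof}

\subsection{Evaluating a jet}\label{SS::evaluate}
To get numerical values out of a jet, we use de la Vall\'ee Poussin means. For $K=2m$ we put
\[ \Pi h:=\sum_{k<K}\min\Big(1,\,2-\frac km\Big)h_ks^k. \]
This operator depends only on $h$ modulo $s^K$ and fixes the polynomials of degree at most $m$. It is
twice a Fej\'er mean minus another one, so its norm is at most $3$ for the supremum norm on any disc
centred at $0$. The next estimate rests on an observation of Babenko~\cite{Babenko}.

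\begin{lemma}
If $\sigma>0$ and $|h|\leq M$ on $|s|<re^\sigma$, then $|h-\Pi h|\leq4Me^{-m\sigma}$ on $|s|\leq r$.
\end{lemma}

\begin{proof}
We may take $r=1$. Let $p=\sum_{k<m}(1-e^{-2\sigma(m-k)})h_ks^k$. The Fourier coefficients of $h-p$ on
the unit circle are those of $h$ on the circle of radius $e^\sigma$, multiplied by
$e^{-m\sigma}e^{-\sigma|k-m|}$. The Poisson kernel has mass one, so $|h-p|\leq Me^{-m\sigma}$. Finally,
$h-\Pi h=(1-\Pi)(h-p)$.
\end{proof}

\subsection{The linear difference equation}\label{SS::linear}
We call $\theta\in\,]-\pi/2,\pi/2[$ {\em regular} if no logarithm of an eigenvalue of $\Lambda$ lies on
the line $\RM e^{-i\theta}$. Since $1$ is not an eigenvalue of $\Lambda$, the other directions form a
discrete subset of $]-\pi/2,\pi/2[$. For $c>0$, let $\mathcal B_{c,\theta}$ be the Banach space of
holomorphic maps $f:H_\theta\to\CM^n$ with norm $\sup e^{cd_\theta}|f|$.

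\begin{lemma}
Let $c>0$ and let $I$ be a compact interval of regular directions. For $\theta\in I$, the operator
$T-L_0$ is invertible on $\mathcal B_{c,\theta}$. The norm of its inverse is bounded by a constant
$C_2\geq1$ which depends only on $\Lambda$, $c$ and $I$.
\end{lemma}

\begin{proof}
On $E_1$ the inverse is $-\sum_{j\geq0}T^j$, since $T$ has norm at most $e^{-c\cos\theta}$.

On $E_2$ we put $\Lambda$ in triangular form, so it is enough to invert $T-\lambda$ for one eigenvalue
$\lambda$. We divide the functions by $\exp(-ce^{-i\theta}t)$. This replaces $\mathcal B_{c,\theta}$ by
the bounded functions, and $\lambda$ by $\lambda\exp(ce^{-i\theta})$, which again has no logarithm on
$\RM e^{-i\theta}$. We keep the name $\lambda$ for this number. It has a logarithm $\omega$ with
\[ 0<\Im(\omega e^{i\theta})<2\pi\cos\theta. \]
The kernel
\[ k(u):=\frac{e^{\omega(u-1)}}{1-e^{2\pi iu}} \]
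satisfies $k(u+1)=\lambda k(u)$. It decreases exponentially at both ends of the line
$\Gamma=\frac12+ie^{i\theta}\RM$, oriented upwards, and of its horizontal translates. For $f$ bounded on
$H_\theta$ and $t\in H_\theta+\frac12$, we put
\[ Sf(t):=\int_\Gamma k(u)f(t-u)\,du. \]
The only pole between $\Gamma-1$ and $\Gamma$ is $u=0$, with residue $-1/(2\pi i\lambda)$. Hence
\[ Sf(t+1)-\lambda Sf(t)=\lambda\Big(\int_{\Gamma-1}-\int_\Gamma\Big)k(u)f(t-u)\,du=f(t). \]
As $\lambda\neq0$, this identity extends $Sf$ to a bounded holomorphic function on $H_\theta$. The
operator $S$ commutes with $T$, so it is a two-sided inverse. All the bounds are continuous in $\theta$.
\end{proof}

\begin{corollary}
If $\theta$ is regular, every petal on $H_\theta$ is slow.
\end{corollary}

\begin{proof}
Suppose that a petal $\g$ lies in $\mathcal B_{c,\theta}$ for some $c>0$. Choose an adapted norm with
$C_2\e\leq1/2$, and translate $\g$ so that $|\g|\leq\delta$. Then $\g=(T-L_0)^{-1}R(\g)$ gives
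$\|\g\|\leq\|\g\|/2$, so $\g\equiv0$.
\end{proof}

\subsection{Construction of a petal}\label{SS::construction}
We now prove part 1) of the theorem of~\ref{SS::petal}. Let $I=[\theta_0-\eta,\theta_0+\eta]$ be any
interval of regular directions. We show that there is a petal on $H_\theta$ for some $\theta\in I$. It is
then slow by the corollary above.

\medskip
{\em The constants.} Let $Q'$ be given by~\ref{SS::direction}, put
\[ c:=\frac{\kappa}{4\nu QQ'}, \]
and let $C_2$ be given by~\ref{SS::linear} for this $c$ and $I$. We choose $\ell>0$, and then $\e$, such
that
\[ 64AC_2\,e^{-c\ell}\leq1,\qquad
\e\leq\min\Big(\frac1{2C_1\nu Q},\ \frac1{4C_1(\ell+1)},\ \frac1{2C_2}\Big). \]
The norm and $\delta$ are now fixed as in~\ref{SS::norms}.

\medskip
{\em The exit point.} Let $K=2m$ be one of the integers given by~\ref{SS::slope}, and assume it is
large. We apply~\ref{SS::direction} to $V_K$ with $N_0=\nu QK$. We get a disc $D$ of radius
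$N\leq\nu QQ'K$, and a point $t_*\in\partial D$ with inward normal $e^{i\theta_K}$, where $\theta_K\in I$.
Put
\[ r:=e^{-V_K(t_*)},\qquad \sigma(t):=\frac{\kappa}{2N}\dist(t,\partial D). \]
Then $\|\Phi(t_*)\|_r=\delta$. For each $t$ inside $D$, the jet $\Phi(t)\in J_K$ has a representative
$h_t$ with
\[ |h_t|\leq\delta\quad\text{ on }\ |s|<re^{\sigma(t)}. \]
Note that $m\sigma(t)\geq c\dist(t,\partial D)$.

By \eqref{E::lip}, $(T-L_0)\Phi=R(\Phi)$ has norm at most $\e\delta$ on $D$. The jet $\Phi$ has degree at
most $nK\leq c_0N$ in $t$. So the lemma of~\ref{SS::low}, applied with $a=0$ and the origin moved to the
centre of $D$, gives $\|\partial\Phi\|_r\leq C_1\e\delta$ on $D$. At the point
$t_1:=t_*+(\ell+1)e^{i\theta_K}$ we therefore have $\|\Phi(t_1)\|_r\geq3\delta/4$. Consequently there is
an $s_*$ with
\[ |s_*|\leq r,\qquad |h_{t_1}(s_*)|\geq3\delta/4. \]

\medskip
{\em An approximate petal.} Consider the polynomial
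\[ g_K(t):=\big(\Pi\,\Phi(t)\big)(s_*). \]
It is bounded by $3\delta$ on $D$. The function $F\circ h_t$ represents $\Phi(t+1)$ and is bounded by
$A\delta$. The lemma of~\ref{SS::evaluate}, applied to $h_t$ and to $F\circ h_t$, gives
\begin{align*}
|g_K(t)-h_t(s_*)|&\leq4\delta\,e^{-c\dist(t,\partial D)},\\
|g_K(t+1)-F(h_t(s_*))|&\leq4A\delta\,e^{-c\dist(t,\partial D)}.
\end{align*}
Hence
\[ |g_K(t+1)-F(g_K(t))|\leq8A\delta\,e^{-c\dist(t,\partial D)},\qquad |g_K(t_1)|\geq\delta/2. \]

We let $K$ tend to infinity along a subsequence for which $\theta_K\to\theta\in I$. The discs $D-t_*$
converge to $H_\theta$. By Montel's theorem, we may assume that the maps $g_K(t_*+\ell e^{i\theta}+t)$
converge on $H_\theta$ to a holomorphic map $g$. It satisfies $|g|\leq3\delta$ and
$|g(e^{i\theta})|\geq\delta/2$. Its error $E:=F(g)-Tg$ lies in $\mathcal B_{c,\theta}$, with
\[ \|E\|\leq8A\delta\,e^{-c\ell}\leq\frac{\delta}{8C_2}. \]

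\medskip
{\em The correction.} The map $\g=g+f$ solves \eqref{E::petal} if
\[ f=(T-L_0)^{-1}\big(R(g+f)-R(g)+E\big). \]
Since $C_2\e\leq1/2$, the right hand side is a contraction of the closed ball of radius $\delta/4$ in
$\mathcal B_{c,\theta}$. Its fixed point gives a solution with $|\g|\leq4\delta$ and
$|\g(e^{i\theta})|\geq\delta/4$. By~\ref{SS::first}, this solution is a petal. \qed

\subsection{The remaining directions}
We prove part 2) of the theorem of~\ref{SS::petal}. Let $|\theta|<\pi/2$, and let $\g_j$ be petals on
$H_j:=H_{\theta_j}$ with $\theta_j\to\theta$. Fix small closed balls $B\subset B'$, centred at the origin,
such that $F^{-1}(B)\subset B'$ and \eqref{E::loj} holds on $B'$.

After a translation, $\g_j$ takes its values in $B$. The formula $\g_j(t)=F^{-1}(\g_j(t+1))$ extends it to
$H_j-1$, with values in $B'$. If the values still lie in $B$, we extend again. This process stops by
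Liouville's theorem. After another translation, $\g_j$ maps $H_j$ into $B'$, and $\g_j(t_j)\notin B$ for
some $t_j\in H_j\setminus(H_j+1)$.

Translating along $\partial H_j$, we may assume that the $t_j$ are bounded. Then the points $t_j+1$ remain
in a compact subset of $H_\theta$ for large $j$, and $|\g_j(t_j+1)|$ is bounded below. A subsequence of
the $\g_j$ therefore converges to a non-zero solution on $H_\theta$. It is a petal by~\ref{SS::first}.

By hypothesis, for every $c>0$ there is a norm with $|F(x)|\geq e^{-c}|x|$ near the origin. So no
non-zero orbit converges exponentially fast, and the petal is slow. This completes the proof of the
petal theorem. \qed

\section{Applications to vector fields and resonances}

\subsection{Multiple singular points}\label{SS::fields}
At a multiple singular point we can now control the direction in the separatrix theorem.

\begin{theorem}
Let $X$ be a germ of holomorphic vector field on $(\CM^n,0)$ with an isolated singular point, and assume
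that $\det DX(0)=0$. Then $X$ has a slow injective half-plane separatrix on $H_\theta$ for a dense set of
$\theta\in\RM$. If $DX(0)$ is nilpotent, this holds for every $\theta$.

In particular, for every $\alpha\in\RM$ the real flow of $e^{i\alpha}X$ has a non-constant trajectory
converging to the origin.
\end{theorem}

\begin{proof}
Let $F=\varphi_h$ be the flow of $X$ at a small complex time $h\neq0$, of arbitrary argument. On a fixed
ball we have $D\varphi_{uh}=\Id+O(|h|)$ for $0\leq u\leq1$, and
\[ F(x)-x=h\Big(\int_0^1D\varphi_{uh}(x)\,du\Big)X(x). \]
So the origin is an isolated multiple fixed point of $F$. Let $\g$ be a slow petal with values in this
ball, defined on $H_\theta$ with $|\theta|\leq\pi/3$ as small as we like. We can take $\theta=0$ if $DX(0)$
is nilpotent. It remains to show that $Y:=\g'-hX(\g)$ vanishes, since then $\g(t/h)$ is the required
separatrix on $hH_\theta$.

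Both $\g'$ and $X(\g)$ solve the linearised equation, so that
\[ Y(t+1)=DF(\g(t))\,Y(t). \]
Let $M(\ell)$ be the supremum of $|Y|$ on $\{d_\theta\geq\ell\}$, which is finite for $\ell>0$. The last
equation gives $M(\ell-1/|h|)\leq CM(\ell)$ for $\ell>1/|h|$, with $C$ independent of $h$. By Cauchy's
inequality, $|Y'|\leq C|h|M(\ell)$ on $\{d_\theta\geq\ell\}$.

On the other hand, differentiating $\varphi_{(1-u)h}(\g(t+u))$ with respect to $u$, we find
\[ 0=\g(t+1)-F(\g(t))=\int_0^1D\varphi_{(1-u)h}(\g(t+u))\,Y(t+u)\,du. \]
For $d_\theta(t)\geq\ell$ the integral equals $Y(t)+O(|h|M(\ell))$. Hence $M(\ell)\leq C'|h|M(\ell)$ with
$C'$ independent of $h$, and $Y=0$ if $|h|$ is small.
\end{proof}

\subsection{Closed leaves and finite orbits}
When the dynamics is simple enough, the two theorems produce analytic curves.

\begin{corollary}
\begin{enumerate}[{\rm 1)}]
\item Let $X$ have an isolated singular point, and assume that its leaves are closed in a punctured
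ball. Then $X$ has an analytic separatrix.
\item Let $F$ be a germ of biholomorphism with an eigenvalue which is a $q$-th root of unity. Then
either $F^q$ has a curve of fixed points through the origin, or it has an attracting and a repelling
slow petal. The first case occurs if all orbits of $F$ in some neighbourhood of the origin are finite.
\end{enumerate}
\end{corollary}

\begin{proof}
For 1), the leaf containing a half-plane separatrix is a closed analytic curve in the punctured ball
which accumulates at the origin. Its closure is analytic by the Remmert--Stein theorem. For 2), we apply
the petal theorem to $F^q$ and $F^{-q}$, and note that the orbits on a slow petal are infinite.
\end{proof}

In dimension two, curves of periodic points for maps with finite orbits were found by Lisboa and
Rib\'on, who need no assumption on the eigenvalues~\cite{LR}.

\subsection{Resonant separatrices}
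In the unfolding of a planar $(1,-1)$-resonance, Pyartli's invariant cylinder corresponds to a fixed
point of the holonomy of a separatrix. At resonance this point merges with the origin, which becomes a
multiple fixed point. The petal theorem describes what is left of such a collision in any dimension.

\begin{corollary}
Let $X$ have eigenvalues $\lambda_1,\dots,\lambda_n$ with $\lambda_1\neq0$ and
$\lambda_2/\lambda_1=p/q$ rational. Let $\Gamma$ be a smooth separatrix tangent to an eigenvector for
$\lambda_1$, and let $\sigma$ be a small loop in $\Gamma$ around the origin. Then at least one of the
following holds:
\begin{enumerate}[{\rm 1)}]
\item the loop $\sigma^q$ lifts to closed loops in the leaves through the points of an analytic curve
lying in a transversal to $\Gamma$;
\item in a transversal to $\Gamma$ there is an injectively immersed half-plane, all of whose leaves
spiral towards $\Gamma$ along the lifts of $\sigma$, and the same is true for $\sigma^{-1}$.
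\end{enumerate}
\end{corollary}

\begin{proof}
The holonomy of $\Gamma$ along $\sigma$ has the eigenvalues $e^{2\pi i\lambda_j/\lambda_1}$, $j\geq2$. We
apply part 2) of the previous corollary.
\end{proof}

The eigenvalues $\lambda_3,\dots,\lambda_n$ are arbitrary here. In contrast with the results
of~\cite{Stolovitch,GvS} on the resonant cone, neither a positivity condition nor a Bruno condition is
required.

\begin{thebibliography}{99}

\bibitem{Abate} M.~Abate, {\em The residual index and the dynamics of holomorphic maps tangent to the
identity}, Duke Math. J. 107 (2001), 173--207.

\bibitem{Abate_survey} M.~Abate, {\em Fatou flowers and parabolic curves}, in: Complex analysis and
geometry, Springer Proc. Math. Stat. 144 (2015), 1--39.

\bibitem{AT} M.~Abate and F.~Tovena, {\em Parabolic curves in $\CM^3$}, Abstr. Appl. Anal. (2003),
275--294.

\bibitem{Babenko} K.~I.~Babenko, {\em Best approximations to a class of analytic functions}, Izv. Akad.
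Nauk SSSR Ser. Mat. 22 (1958), 631--640.

\bibitem{BM} F.~Bracci and L.~Molino, {\em The dynamics near quasi-parabolic fixed points of holomorphic
diffeomorphisms in $\CM^2$}, Amer. J. Math. 126 (2004), 671--686.

\bibitem{BCL} F.~E.~Brochero Mart\'inez, F.~Cano and L.~L\'opez-Hernanz, {\em Parabolic curves for
diffeomorphisms in $\CM^2$}, Publ. Mat. 52 (2008), 189--194.

\bibitem{Brody} R.~Brody, {\em Compact manifolds and hyperbolicity}, Trans. Amer. Math. Soc. 235 (1978),
213--219.

\bibitem{CR} C.~Camacho and R.~Rosas, {\em Invariant sets near singularities of holomorphic foliations},
Ergodic Theory Dynam. Systems 36 (2016).

\bibitem{CS} C.~Camacho and P.~Sad, {\em Invariant varieties through singularities of holomorphic vector
fields}, Ann. of Math. 115 (1982), 579--595.

\bibitem{Ecalle} J.~\'Ecalle, {\em Les fonctions r\'esurgentes, tome III}, Publ. Math. Orsay, 1985.

\bibitem{Fatou} P.~Fatou, {\em Sur les \'equations fonctionnelles}, Bull. Soc. Math. France 47 (1919),
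161--271.

\bibitem{GvS} M.~Garay and D.~van Straten, {\em Versal deformations of vector field singularities},
arXiv:2011.06802.

\bibitem{GL} X.~G\'omez-Mont and I.~Luengo, {\em Germs of holomorphic vector fields in $\CM^3$ without a
separatrix}, Invent. Math. 109 (1992), 211--219.

\bibitem{Hakim} M.~Hakim, {\em Analytic transformations of $(\CM^p,0)$ tangent to the identity}, Duke
Math. J. 92 (1998), 403--428.

\bibitem{Hormander} L.~H\"ormander, {\em The analysis of linear partial differential operators I},
Springer, 1983.

\bibitem{Leau} L.~Leau, {\em \'Etude sur les \'equations fonctionnelles \`a une ou \`a plusieurs
variables}, Ann. Fac. Sci. Toulouse 11 (1897).

\bibitem{LR} L.~Lisboa and J.~Rib\'on, {\em A fixed point curve theorem for finite orbits local
diffeomorphisms}, Ergodic Theory Dynam. Systems 43 (2023).

\bibitem{LRSV} L.~L\'opez-Hernanz, J.~Rib\'on, F.~Sanz S\'anchez and L.~Vivas, {\em Stable manifolds of
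biholomorphisms in $\CM^n$ asymptotic to formal curves}, Proc. London Math. Soc. 125 (2022), 277--317.

\bibitem{LO} I.~Luengo and J.~Olivares, {\em Germs of holomorphic vector fields in $\CM^m$ without a
separatrix}, Trans. Amer. Math. Soc. 352 (2000), 5511--5524.

\bibitem{MP} M.~Mart\'in-Vega and D.~Panazzolo, {\em Bruno ideal and the variety of centers for singular
germs of vector fields}, arXiv:2602.13527.

\bibitem{MR} S.~Mongodi and M.~Ruggiero, {\em Birational properties of tangent to the identity germs
without non-degenerate characteristic directions}, J. London Math. Soc. (2023).

\bibitem{Neishtadt} A.~I.~Neishtadt, {\em The separation of motions in systems with rapidly rotating
phase}, J. Appl. Math. Mech. 48 (1984), 133--139.

\bibitem{PM} R.~P\'erez-Marco, {\em Fixed points and circle maps}, Acta Math. 179 (1997), 243--294.

\bibitem{Pyartli} A.~S.~Pyartli, {\em Birth of complex invariant manifolds close to a singular point of a
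parametrically dependent vector field}, Funct. Anal. Appl. 6 (1972), 339--340.

\bibitem{RR} J.~C.~Rebelo and H.~Reis, {\em $2$-dimensional Lie algebras and separatrices for vector
fields on $(\CM^3,0)$}, arXiv:1410.3527.

\bibitem{Stolovitch} L.~Stolovitch, {\em Sur un th\'eor\`eme de Dulac}, Ann. Inst. Fourier 44 (1994),
1397--1433.

\bibitem{Zalcman} L.~Zalcman, {\em A heuristic principle in complex function theory}, Amer. Math. Monthly
82 (1975), 813--817.

\end{thebibliography}
\end{document}
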